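\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\div{\mathrm{div}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title{On gradient bounds for fourth order equations of Aviles--Giga type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove interior regularity, in every dimension, for weak solutions of $\eps^2\Delta^2u-\div(a(|\nabla u|)\nabla u)=g$.
The admissible nonlinearities include the $p$-Laplacian for all $p>2$ and the Aviles--Giga potential. No relation between growth and dimension is imposed, and for $g=0$ the gradient estimate does not depend on $\eps$.
For critical points of the Aviles--Giga functional in $\R^N$ with bounded energy, we show that the slope is asymptotically at most $\sqrt N$ in the interior.
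In dimensions two and three, all critical points with given clamped boundary data are Lipschitz up to the boundary, uniformly in $\eps$.

\bigskip

\noindent
{\footnotesize \textbf{AMS-Subject Classification}}. {\footnotesize 35J30, 35B45, 35B50, 35B25, 49N60.}
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Many pattern formation models combine an energy depending on the slope of a function with a small penalization of its curvature. The best known example is the Aviles--Giga functional
\begin{equation}\label{AG}
E_\eps(u):=\int_\Omega \frac{\eps}{2}|D^2u|^2+\frac1{4\eps}\big(1-|\nabla u|^2\big)^2\,dx .
\end{equation}
It was proposed in \cite{ag} in connection with liquid crystals. It also describes thin film blisters \cite{og}, convection rolls \cite{einp} and, through its gradient flow, epitaxial growth with slope selection \cite{ll}. The limit $\eps\to0$ has been studied intensively: see \cite{jk,adm,dkmo} for lower bounds and compactness, and \cite{llp} for recent work on the limit states.

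Pointwise information on the critical points is much scarcer. In Ginzburg--Landau theory the order parameter is bounded by the maximum principle, and most of the analysis starts from this fact. In \eqref{AG} the order parameter is a gradient, so it cannot be truncated, and the Euler--Lagrange equation has order four. The results of \cite{adm,dkmo} control $\nabla u$ in integral norms, while \cite{lqt} studies the dependence on $\eps$ of gradient bounds for the gradient flow in dimension $N\le3$. To our knowledge, it has remained open whether the gradients of critical points stay bounded as $\eps\to0$, even for minimizers in the plane.

A related problem arises for fixed $\eps$. For the equation $\Delta^2u=\Delta_pu$, bootstrap arguments give regularity when $p<2N/(N-2)$, and critical equations of this kind are treated in \cite{uv}. For larger $p$ the equation is supercritical. If the nonlinearity is a monotone function of $u$ alone, classical solutions exist for arbitrary growth by a theorem of Tomi \cite{tomi} (see also \cite{gs,ggs}). If the bilaplacian is absent, the gradient is bounded by the theorems of Ural'tseva and Uhlenbeck \cite{ur,uh}. We know of no regularity result valid in all dimensions when both the bilaplacian and a supercritical gradient term are present.

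\smallskip

In this paper we solve both problems. Let $\Omega\subset\R^N$ be open, with $N\ge2$, let $\eps>0$, and consider
\begin{equation}\label{eq}
\eps^2\Delta^2u-\div\big(a(|\nabla u|)\nabla u\big)=g\qquad\text{in }\Omega .
\end{equation}
Here $a\in C([0,\infty))\cap C^1((0,\infty))$ and $a'>0$. We put $a_0:=a(0)$ and
\[
\lambda(t):=\sqrt{t\,a'(t)},\qquad \Lambda(t):=\int_0^t\lambda(s)\,ds,\qquad W(t):=\int_0^t(a(s)-a_0)\,s\,ds .
\]
Our hypotheses are that $\lambda$ is locally Lipschitz in $(0,\infty)$, that for some $\kappa\ge1$
\begin{equation}\label{H1}
\kappa^{-1}\lambda(t)\le t\lambda'(t)\le\kappa\lambda(t)\qquad\text{for a.e. }t>0,
\end{equation}
and that
\begin{equation}\label{H2}
\text{either }a_0\ge0,\quad\text{or}\quad 0<\liminf_{t\to0}\frac{\lambda(t)}t\le\limsup_{t\to0}\frac{\lambda(t)}t<\infty .
\end{equation}
The two model cases are $a(t)=t^{p-2}$ with $p>2$, where $\Lambda$ is a multiple of $t^{p/2}$, and $a(t)=t^2-1$, where $\Lambda(t)=t^2/\sqrt2$.

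A \emph{weak solution} is a function $u\in H^2_{\rm loc}(\Omega)$, with $W(|\nabla u|)\in L^1_{\rm loc}(\Omega)$, that satisfies \eqref{eq} in the sense of distributions. A \emph{critical point} of $E_\eps$ is a weak solution with $a(t)=t^2-1$ and $g=0$. The quantity we estimate is
\[
\Pi:=\Lambda(|\nabla u|)+\eps|\Delta u| .
\]

The following statement collects Theorems \ref{thm:reg}, \ref{thm:int} and \ref{thm:bdry}.

\begin{theorem}\label{main}
Let $N\ge2$.
\begin{enumerate}
\item Assume \eqref{H1} and \eqref{H2}, and let $g\in L^q_{\rm loc}(\Omega)$ with $N/2<q<\infty$. Then every weak solution of \eqref{eq} belongs to $W^{4,q}_{\rm loc}(\Omega)$, and for every ball $B_r\Subset\Omega$
\begin{equation}\label{est}
\sup_{B_{r/2}}\Pi\le C\left[\Big(\frac1{r^N}\int_{B_r}\Pi^2\,dx\Big)^{1/2}+b+\frac{r^{2-N/q}}{\eps}\,\|g\|_{L^q(B_r)}\right].
\end{equation}
Here $C$ depends only on $N,\kappa,q$. The constant $b$ depends only on $N,\kappa,a$, and it vanishes if $a_0\ge0$.
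\item Critical points of $E_\eps$ are smooth. If $u_\eps$ are critical points with $\eps E_\eps(u_\eps)\to0$, then for every compact $K\subset\Omega$
\[
\limsup_{\eps\to0}\ \sup_K\Big(|\nabla u_\eps|^2+\sqrt2\,\eps|\Delta u_\eps|\Big)\le N .
\]
\item Let $N\le3$, let $\Omega$ be bounded and smooth, and let $u_0\in C^\infty(\overline\Omega)$. There is $C=C(\Omega,u_0)$ such that, for all $\eps\in(0,1]$, every critical point $u\in u_0+H^2_0(\Omega)$ of $E_\eps$ satisfies
\[
\sup_\Omega\Big(|\nabla u|^2+\eps|\Delta u|\Big)\le C .
\]
\end{enumerate}
\end{theorem}

Some comments on these statements are in order.

Part $(1)$ gives, in particular, that weak solutions of $\Delta^2u=\Delta_pu$ are of class $C^{3,\alpha}$ for all $p>2$ and all $N$. The integral in \eqref{est} is controlled by the natural energy of the equation. Thus, for $g=0$, we have a Lipschitz estimate that is stable in the singular limit $\eps\to0$.

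Part $(2)$ applies to every family with bounded energy, and the bound depends neither on the energy nor on the domain. We do not claim that the constant $N$ is optimal.

Part $(3)$ requires neither minimality nor an energy bound, and it covers the usual conditions $u=0$, $\partial_\nu u=-1$ on $\partial\Omega$. The restriction $N\le3$ is used only for elliptic regularity at scale $\eps$ near the boundary. We leave open the clamped problem in higher dimension.

\smallskip

The proofs rest on the two functions
\[
P_\pm:=\Lambda(|\nabla u|)\pm\eps\Delta u ,\qquad \max\{P_+,P_-\}=\Pi .
\]
Neither satisfies a maximum principle by itself. However, they solve a weakly coupled second order system, with opposite drifts of size $1/\eps$, which is cooperative wherever $a\geq0$. When the same convex function of $P_+$ and of $P_-$ is summed, the drifts cancel to leading order. This yields a Caccioppoli inequality that is uniform in $\eps$.

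For \eqref{AG}, the equations $\sqrt2P_\pm=1$ are, up to normalization, the self-dual equations used in \cite{einp} to build special solutions. The use of auxiliary functions of this type goes back to the $P$-function method, see \cite{mo}, and \cite{gm,fwx} for fourth order equations. Our choice of the pair follows the theory of invariant regions and entropies for hyperbolic systems with viscosity or relaxation \cite{ccs,cll}, with $P_\pm$ playing the role of Riemann invariants. At a clamped boundary $\Delta u$ is not prescribed. There we replace the missing comparison principle by a barrier inserted in exponential test functions, a device familiar from equations with natural growth \cite{bmp}.

\smallskip

Section \ref{sec:id} contains the system for $P_\pm$, and Section \ref{sec:apriori} the a priori estimates. In Section \ref{sec:reg} we pass to weak solutions. Sections \ref{sec:int} and \ref{sec:bdry} deal with the Aviles--Giga functional, in the interior and at the boundary respectively. Section \ref{sec:further} treats other boundary conditions, higher derivatives and a Liouville theorem.

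\section{A second order system for the slope and the Laplacian}\label{sec:id}

Since \eqref{H1} remains true when $\kappa$ is increased, we assume from now on that $\kappa\ge N$. We start with some elementary bounds.

\begin{lemma}\label{lem:el}
For all $t>0$ we have
\begin{equation}\label{el}
\frac{\lambda^2}{2\kappa}\le a-a_0\le\frac\kappa2\lambda^2,\qquad
\frac{t\lambda}{\kappa+1}\le\Lambda\le t\lambda,\qquad
C^{-1}\Lambda^2\le W\le C\Lambda^2,
\end{equation}
and $W(2t)\le CW(t)$, with $C=C(\kappa)$. Moreover, there is $b\ge0$, equal to zero if $a_0\ge0$, such that
\begin{equation}\label{bb}
\frac{t\,a(t)}{\lambda(t)}\ge\frac{\Lambda(t)}{4\kappa}-b\qquad\text{for all }t>0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{H1}, $(s/t)^\kappa\le\lambda(s)/\lambda(t)\le(s/t)^{1/\kappa}$ for $s\le t$. Since $a(t)-a_0=\int_0^t\lambda(s)^2s^{-1}ds$, integration gives \eqref{el} and the doubling property. This also proves \eqref{bb} with $b=0$ when $a_0\ge0$.

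If $a_0<0$, define $t_0$ by $\lambda(t_0)^2=4\kappa|a_0|$ and set
\begin{equation}\label{defb}
b:=|a_0|\sup_{0<t\le t_0}\frac t{\lambda(t)},
\end{equation}
which is finite by \eqref{H2}. For $t\ge t_0$ we have $a\ge\lambda^2/(4\kappa)$. For $t\le t_0$ we have $ta/\lambda\ge t\lambda/(2\kappa)-b$. In both cases \eqref{bb} follows.
\end{proof}

In the rest of this section and in Section \ref{sec:apriori} we assume, in addition, that
\begin{equation}\label{strong}
u\in W^{4,q}_{\rm loc}(\Omega)\text{ solves \eqref{eq}, and }\lambda(t)/t\text{ is bounded near }t=0 .
\end{equation}
Then $u\in C^2(\Omega)$, and $\lambda$ is locally Lipschitz in $[0,\infty)$. We write
\[
w:=|\nabla u|,\qquad v:=\Delta u,\qquad \mu:=\frac{\lambda(w)}w,\qquad B:=\mu\nabla u ,
\]
and we omit the argument $w$ in $a$, $\lambda$ and $\Lambda$. The field $B$ is locally Lipschitz. On the set $\{w=0\}$ we have $D^2u=0$ a.e., and there we put $\mu:=0$.

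\begin{lemma}\label{lem:id}
Under \eqref{strong}, the functions $P_\pm=\Lambda\pm\eps v$ are continuous, belong to $W^{2,q}_{\rm loc}\cap W^{1,2}_{\rm loc}$, and satisfy
\begin{equation}\label{sys}
\Delta P_\pm\mp\frac1\eps B\cdot\nabla P_\pm=\mathcal D\pm\frac1\eps\,(av+g)\qquad\text{a.e. in }\Omega ,
\end{equation}
where $\mathcal D:=\mathrm{tr}(DB\,D^2u)$. Furthermore,
\begin{equation}\label{kato}
\mathcal D\ge\frac\mu\kappa|D^2u|^2,\qquad|\div B|\le\kappa\sqrt N\,\mu|D^2u| .
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla\Lambda=D^2u\,B$. Together with $W^{2,q}_{\rm loc}\cap L^\infty_{\rm loc}\subset W^{1,2q}_{\rm loc}$, this gives the stated regularity, and also
\[
\Delta\Lambda=B\cdot\nabla v+\mathcal D .
\]
Let $e:=\nabla u/w$. Since $wa'(w)=\lambda^2$, equation \eqref{eq} reads
\[
\eps^2\Delta v=av+\lambda^2\,D^2u\,e\cdot e+g=av+B\cdot\nabla\Lambda+g .
\]
Adding $\pm\eps^{-1}$ times this identity to the previous one, we obtain \eqref{sys}.

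Finally, $DB=S\,D^2u$ a.e., where $S:=\mu(I-e\otimes e)+\lambda'(w)\,e\otimes e$. If $\lambda'$ does not exist or violates \eqref{H1} at the value $w(x)$, we replace it by $\mu$; this is harmless, because $\nabla w=0$ a.e. on the set of such points. By \eqref{H1} the eigenvalues of $S$ lie in $[\mu/\kappa,\kappa\mu]$, and \eqref{kato} follows.
\end{proof}

\section{Interior a priori estimates}\label{sec:apriori}

The next inequality is the core of the paper.

\begin{proposition}\label{prop:cacc}
Assume \eqref{strong}. Let $h\ge16\kappa Nb$, $k\ge k_0:=128\kappa^4N$ and $Z:=(\Pi-h)_+$. Then, for all $\zeta\in C^\infty_c(\Omega)$,
\begin{equation}\label{cacc}
\int_\Omega\zeta^2|\nabla Z^{k/2}|^2\,dx\le Ck\int_\Omega Z^{k-1}\Big(\Pi\,|\nabla\zeta|^2+\frac{|g|}\eps\,\zeta^2\Big)dx ,
\end{equation}
where $C=C(N,\kappa)$.
\end{proposition}

\begin{proof}
Let $\phi(t):=(t-h)_+^k$. We denote by $\phi_\pm,\phi'_\pm,\phi''_\pm$ the values of $\phi,\phi',\phi''$ at $P_\pm$. With $s:=\eps|v|$, the two values $P_\pm$ are $\Pi$ and $\Pi-2s$. We set
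\[
\delta_0:=\phi(\Pi)-\phi(\Pi-2s),\qquad\delta_1:=\phi'(\Pi)-\phi'(\Pi-2s),
\]
so that $|\phi_+-\phi_-|=\delta_0$ and $\eps v\,(\phi'_+-\phi'_-)=s\delta_1$.
\medskip

\noindent{\bf Step 1: Summing the two equations.}
By \eqref{sys} and the chain rule,
\[
\Delta(\phi_++\phi_-)-\frac1\eps B\cdot\nabla(\phi_+-\phi_-)
=\sum_\pm\big(\phi''_\pm|\nabla P_\pm|^2+\phi'_\pm\mathcal D\big)+\frac{av+g}\eps(\phi'_+-\phi'_-).
\]
Therefore
\begin{equation}\label{ent}
\Delta(\phi_++\phi_-)-\frac1\eps\div\big((\phi_+-\phi_-)B\big)\ge\sum_\pm\phi''_\pm|\nabla P_\pm|^2+I-\frac{|g|}\eps\phi'(\Pi),
\end{equation}
where
\begin{equation}\label{defI}
I:=\phi'(\Pi)\,\mathcal D+\frac{a\,s\,\delta_1}{\eps^2}-\frac{\delta_0}\eps|\div B| .
\end{equation}

\noindent{\bf Step 2: A pointwise inequality.}
We claim that, with $\theta=1/(2\kappa)$,
\begin{equation}\label{point}
I\ge\theta\,\phi'(\Pi)\,\mu|D^2u|^2\qquad\text{a.e. in }\Omega .
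\end{equation}
It suffices to consider points where $Z>0$ and $w>0$. Let $m:=\min\{s,Z/k\}$. By convexity $\delta_0\le2s\phi'(\Pi)$, and also $\delta_0\le\phi(\Pi)=\phi'(\Pi)Z/k$. Moreover,
\[
\frac{\delta_1}{\phi'(\Pi)}=1-\Big(1-\frac{2s}Z\Big)_+^{k-1}\ge1-e^{-ks/Z}\ge\frac12\min\Big\{1,\frac{ks}Z\Big\}.
\]
Since $Z\le\Pi$, we conclude that
\begin{equation}\label{deltas}
\delta_0\le2m\,\phi'(\Pi),\qquad\frac{km}{2\Pi}\le\frac{\delta_1}{\phi'(\Pi)}\le1 .
\end{equation}
By \eqref{kato}, \eqref{deltas} and Young's inequality,
\[
\frac{\delta_0}\eps|\div B|\le\phi'(\Pi)\,\mu\Big(\frac{|D^2u|^2}{4\kappa}+\frac{4\kappa^3Nm^2}{\eps^2}\Big).
\]
As $|D^2u|^2\ge s^2/(N\eps^2)$, the claim follows once we show that
\begin{equation}\label{toshow}
4\kappa^3Nm^2\le\frac{s^2}{4\kappa N}+\frac a\mu\,\frac{s\,\delta_1}{\phi'(\Pi)} .
\end{equation}
By \eqref{bb} we have $a/\mu\ge\Lambda/(4\kappa)-b$, and $b\le\Pi/(16\kappa N)$ because $\Pi>h$. Since $\Pi=\Lambda+s$, there are two cases.

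If $s\ge\Pi/2$, then $m\le2s/k$ and $b\le s/(8\kappa N)$. The right hand side of \eqref{toshow} is at least $s^2/(8\kappa N)$, and the left hand side is at most $16\kappa^3Ns^2/k^2$.

If $\Lambda\ge\Pi/2$, then $a/\mu\ge\Pi/(16\kappa)$. By \eqref{deltas}, the right hand side of \eqref{toshow} is at least $ksm/(32\kappa)\ge km^2/(32\kappa)$.

In both cases \eqref{toshow} holds for $k\ge k_0$.
\medskip

\noindent{\bf Step 3: Integration.}
We multiply \eqref{ent} by $\zeta^2$ and integrate by parts. The left hand side becomes the integral of
\[
-2\zeta\nabla\zeta\cdot\sum_\pm\phi'_\pm\nabla P_\pm+\frac2\eps(\phi_+-\phi_-)\,\zeta\,B\cdot\nabla\zeta .
\]
The first term is at most $\frac12\zeta^2\sum_\pm\phi''_\pm|\nabla P_\pm|^2+CZ^k|\nabla\zeta|^2$.
In the second one the factor $1/\eps$ disappears, because $\delta_0\le2\eps|v|\phi'(\Pi)$. Recalling that $|B|=\lambda$ and $\lambda^2/\mu=\lambda w\le(\kappa+1)\Pi$, this term is at most
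\[
4\phi'(\Pi)\lambda|v||\zeta||\nabla\zeta|\le\theta\,\phi'(\Pi)\mu|D^2u|^2\zeta^2+\frac C\theta\,\phi'(\Pi)\,\Pi\,|\nabla\zeta|^2 .
\]
The first summand is absorbed by \eqref{point}. Since
\[
\sum_\pm\phi''_\pm|\nabla P_\pm|^2\ge\phi''(\Pi)|\nabla\Pi|^2\ge|\nabla Z^{k/2}|^2\qquad\text{a.e.},
\]
we arrive at \eqref{cacc}.
\end{proof}

\begin{proposition}\label{prop:sup}
Under \eqref{strong}, estimate \eqref{est} holds with $b$ as in Lemma \ref{lem:el}.
\end{proposition}

\begin{proof}
The function $u(rx)/r$ solves \eqref{eq} with $\eps/r$ and $rg(rx)$ in place of $\eps$ and $g$, and $\Pi$ is invariant under this scaling. So we may assume $r=1$.

Take $h:=16\kappa Nb$, any $M>h+\eps^{-1}\|g\|_{L^q(B_1)}$, and $Y:=\max\{Z,M\}$. Then $\Pi\le2Y$, and $V:=|g|/(\eps M)$ satisfies $\|V\|_{L^q(B_1)}\le1$. From \eqref{cacc},
\[
\int\zeta^2|\nabla Y^{k/2}|^2\,dx\le Ck\int Y^k\big(|\nabla\zeta|^2+V\zeta^2\big)dx\qquad\text{for all }k\ge k_0,\ \zeta\in C_c^\infty(B_1).
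\]
Since $q>N/2$, Moser's iteration (see \cite[Section 4.2]{hl}) gives
\[
\sup_{B_\rho}Y\le C(\rho'-\rho)^{-\sigma}\|Y\|_{L^{k_0}(B_{\rho'})}\qquad\text{for }\tfrac12\le\rho<\rho'\le1,
\]
with $C$ and $\sigma$ depending only on $N,\kappa,q$. As $Y$ is bounded, the usual interpolation and absorption argument lowers the exponent from $k_0$ to $2$. We get $\sup_{B_{1/2}}Y\le C\|Y\|_{L^2(B_1)}$, and \eqref{est} follows because $Y\le\Pi+M$.
\end{proof}

\section{Regularity of weak solutions}\label{sec:reg}

We now prove part $(1)$ of Theorem \ref{main}, by approximating $a$ with subcritical nonlinearities that have the same structure constants.

\begin{theorem}\label{thm:reg}
Assume \eqref{H1} and \eqref{H2}, and let $g\in L^q_{\rm loc}(\Omega)$ with $N/2<q<\infty$. Then every weak solution $u$ of \eqref{eq} belongs to $W^{4,q}_{\rm loc}(\Omega)$ and satisfies \eqref{est}.
\end{theorem}

\begin{proof}
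Fix a ball $B_r\Subset\Omega$. If $a_0<0$, we take for the moment $r$ so small that
\begin{equation}\label{small}
|a_0|\int_{B_r}|\nabla\varphi|^2\,dx\le\frac{\eps^2}2\int_{B_r}|\Delta\varphi|^2\,dx\qquad\text{for all }\varphi\in H^2_0(B_r).
\end{equation}
For $z\in u+H^2_0(B_r)$, let
\[
J(z):=\int_{B_r}\frac{\eps^2}2|\Delta z|^2+W(|\nabla z|)+\frac{a_0}2|\nabla z|^2-g(z-u)\,dx .
\]
The last term is continuous on $H^2$, since $q>N/2$.
\medskip

\noindent{\bf Step 1: $u$ is the only minimizer of $J$.}
Let $J(z)<\infty$, and extend $\varphi:=z-u$ by zero. By the doubling property, $W(|\nabla\varphi|)$ is integrable. The mollifications $\varphi_\delta$ are admissible test functions in \eqref{eq} and converge to $\varphi$ in $H^2$. By Jensen's inequality, the functions $W(|\nabla\varphi_\delta|)$ are equi-integrable. By \eqref{el}, $(a(t)-a_0)\,t\,t'\le C(W(t)+W(t'))$ for all $t,t'\ge0$. Hence Vitali's theorem allows us to test \eqref{eq} with $\varphi$. The convexity of $\xi\mapsto W(|\xi|)$, and \eqref{small} if $a_0<0$, then give
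\[
J(z)\ge J(u)+\frac{\eps^2}4\int_{B_r}|\Delta\varphi|^2\,dx .
\]

\noindent{\bf Step 2: The approximating problems.}
For large $j$, define
\[
\lambda_j(t):=\begin{cases}jt\,\lambda(1/j)&\text{if }t\le1/j,\\ \lambda(t)&\text{if }1/j\le t\le j,\\ \lambda(j)\,(t/j)^{1/\kappa}&\text{if }t\ge j.\end{cases}
\]
Let $a_j(t):=a_0+\int_0^t\lambda_j(s)^2s^{-1}ds$, and define $\Lambda_j$, $W_j$ and $J_j$ accordingly. Then \eqref{H1} holds with the same $\kappa$, and by \eqref{defb} inequality \eqref{bb} holds with the same $b$. Moreover, $\Lambda_j\to\Lambda$ and $W_j\to W$ locally uniformly. Since $\lambda_j\le\lambda$ on $[1/j,\infty)$, we also have $W_j(t)\le W(t)+\lambda(1/j)^2t^2$.

By direct methods, $J_j$ has a minimizer $u_j\in u+H^2_0(B_r)$, which solves \eqref{eq} with $a_j$ in place of $a$. Since $\kappa\ge N$, we have $|a_j(t)|\,t\le C_j(1+t)^{1+2/N}$. Suppose that $\nabla u_j\in L^m_{\rm loc}$ for some $m\ge2$. Then linear theory and Sobolev embedding give $\nabla u_j\in L^{m'}_{\rm loc}$ whenever
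\[
\frac1{m'}>\frac{1+2/N}m-\frac2N=\frac1m-\frac2N\Big(1-\frac1m\Big).
\]
After finitely many steps $\nabla u_j$ is locally bounded, and then $u_j\in W^{4,q}_{\rm loc}(B_r)$. So Proposition \ref{prop:sup} applies to $u_j$ in the balls $B_{r'}$ with $r'<r$, and hence in $B_r$.
\medskip

\noindent{\bf Step 3: Passing to the limit.}
By dominated convergence, $J_j(u_j)\le J_j(u)\to J(u)$. Thus $u_j$ is bounded in $H^2(B_r)$. Along a subsequence it converges weakly to some $z$, with $\nabla u_j\to\nabla z$ in $L^2$ and a.e. Lower semicontinuity and Fatou's lemma give $J(z)\le\liminf J_j(u_j)\le J(u)$, so $z=u$ by Step 1. It follows that
\[
\int_{B_r}|\Delta u_j|^2\to\int_{B_r}|\Delta u|^2,\qquad\int_{B_r}W_j(|\nabla u_j|)\to\int_{B_r}W(|\nabla u|).
\]
By \eqref{el}, we can therefore pass to the limit in \eqref{est}, up to changing $C$.

In particular, $\nabla u$ and $\Delta u$ are locally bounded in $\Omega$. Then $u\in W^{2,m}_{\rm loc}$ for all finite $m$. Since $\xi\mapsto a(|\xi|)\xi$ is locally Lipschitz, \eqref{eq} gives $u\in W^{4,q}_{\rm loc}(\Omega)$.

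If $a_0\ge0$, the ball was arbitrary and the proof is complete. If $a_0<0$, then by \eqref{H2} we now know that \eqref{strong} holds for $u$ itself, and Proposition \ref{prop:sup} gives \eqref{est} in every ball.
\end{proof}

\section{The Aviles--Giga functional: interior bounds}\label{sec:int}

In this section and the next one, $a(t)=t^2-1$ and $g=0$. Critical points are smooth by Theorem \ref{thm:reg} and Schauder estimates. We have
\[
B=\sqrt2\,\nabla u,\qquad\mathcal D=\sqrt2\,|D^2u|^2,\qquad\mathcal P:=\sqrt2\,\Pi=|\nabla u|^2+\sqrt2\,\eps|\Delta u| .
\]
We first prove a maximum principle.

\begin{proposition}\label{prop:max}
Let $u$ be a critical point of $E_\eps$ in a connected open set. If $\mathcal P$ attains its supremum at an interior point, then either $\sup\mathcal P\le N$ or $u$ is affine.
\end{proposition}

\begin{proof}
Let $M:=\sup\Pi$, suppose that $\sqrt2M>N$, and let $\Pi(x_0)=M$. If $\pm v(x_0)>0$, then $P_\pm$ has a maximum at $x_0$, and at this point \eqref{sys} gives
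\[
0\ge\frac{\sqrt2\,v^2}N+\frac{(w^2-1)|v|}\eps\ge\frac{|v|}\eps\Big(\frac{\mathcal P}N-1\Big)>0 ,
\]
which is impossible. So $v(x_0)=0$ and $w(x_0)^2>N$, and therefore $a>0$ near $x_0$.

The functions $U_\pm:=M-P_\pm$ are nonnegative and both vanish at $x_0$. Since $\pm2\eps v=U_\mp-U_\pm$, near $x_0$ we have
\begin{equation}\label{coop}
\Delta U_\pm\mp\frac1\eps B\cdot\nabla U_\pm=-\mathcal D-\frac a{2\eps^2}(U_\mp-U_\pm)\le\frac a{2\eps^2}\,U_\pm .
\end{equation}
By the strong maximum principle $U_\pm\equiv0$ near $x_0$, and then $\mathcal D=0$ there. Thus the set $\{\Pi=M\}$ is open and closed, and $D^2u$ vanishes on it.
\end{proof}

The same threshold can be reached in the local estimate, and this gives part $(2)$ of Theorem \ref{main}.

\begin{theorem}\label{thm:int}
Let $u_\eps$ be critical points of $E_\eps$ in $\Omega$ with $\eps E_\eps(u_\eps)\to0$. Then $\limsup_{\eps\to0}\sup_K\mathcal P\le N$ for every compact $K\subset\Omega$.
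\end{theorem}

\begin{proof}
Fix $\delta\in(0,1)$ and $h_0:=(N+\delta)/\sqrt2$.
\medskip

\noindent{\bf Step 1: Lowering the level.}
We show that there are $\theta>0$ and $k$, depending only on $N$ and $\delta$, such that \eqref{point} holds for every $h\ge h_0$. Here $\mu=\sqrt2$ and $\div B=\sqrt2\,v$, so \eqref{defI} reads
\[
I=\sqrt2\,\phi'(\Pi)|D^2u|^2+\frac s{\eps^2}\big(a\delta_1-\sqrt2\,\delta_0\big).
\]
In view of \eqref{deltas}, it is enough to check that, where $\Pi>h$,
\begin{equation}\label{toshow2}
(1-\theta)\frac{\sqrt2\,s}N+a\,\frac{\delta_1}{\phi'(\Pi)}\ge2\sqrt2\,m .
\end{equation}
Recall that $\mathcal P=w^2+\sqrt2\,s\ge N+\delta$.

Suppose first that $w^2\le3/2$. If $w^2\le1$, then $\sqrt2s/N+a\ge\mathcal P/N-1$. If $1\le w^2\le3/2$, then $a\ge0$ and $\sqrt2s\ge\mathcal P/4$. In both cases
\[
\frac{\sqrt2\,s}N+\min\{a,0\}\ge c(N,\delta)\,\mathcal P .
\]
Since $s\le\mathcal P$ and $m\le\mathcal P/k$, inequality \eqref{toshow2} holds for small $\theta$ and large $k$.

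Suppose now that $w^2\ge3/2$, so that $a\ge w^2/3$. If $s\ge\Pi/2$, then $m\le2s/k$. If $\Lambda\ge\Pi/2$, then $a\ge\Pi/5$, and $a\delta_1/\phi'(\Pi)\ge km/10$ by \eqref{deltas}. Again \eqref{toshow2} holds for large $k$.

By Steps 1 and 3 in the proof of Proposition \ref{prop:cacc}, inequality \eqref{cacc} holds for this $k$ and all $h\ge h_0$, with $C=C(N,\delta)$.
\medskip

\noindent{\bf Step 2: Iteration.}
Let $B_{2r}\Subset\Omega$. The assumption on the energy implies that $\mathcal P-1\to0$ in $L^2(\Omega)$. By \eqref{est}, $\Pi$ is then bounded in $B_r$, uniformly for small $\eps$. Define
\[
h_j:=h_0+\delta(1-2^{-j}),\qquad r_j:=\frac r2(1+2^{-j}),\qquad Y_j:=\int_{B_{r_j}}(\Pi-h_j)_+^k\,dx .
\]
We have
\[
(\Pi-h_{j+1})_+^{k-1}\le C2^j(\Pi-h_j)_+^k,\qquad|\{\Pi>h_{j+1}\}\cap B_{r_j}|\le C2^{kj}Y_j .
\]
Hence \eqref{cacc} and the Sobolev and H\"older inequalities give $Y_{j+1}\le C^{j+1}Y_j^{1+1/N}$, with $C$ independent of $\eps$ and $j$. Moreover $Y_0\to0$ as $\eps\to0$, because $\Pi$ is bounded in $B_r$ and $\sqrt2h_0>1$. So $Y_j\to0$ as $j\to\infty$ when $\eps$ is small, that is, $\Pi\le h_0+\delta$ in $B_{r/2}$. We conclude by covering $K$ with such balls and letting $\delta\to0$.
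\end{proof}

\section{The Aviles--Giga functional: clamped boundary conditions}\label{sec:bdry}

Let $\Omega$ be bounded and smooth, and let $u_0\in C^\infty(\overline\Omega)$. By Proposition \ref{prop:max}, a global bound reduces to a bound for $\eps\Delta u$ on $\partial\Omega$. We obtain it from an energy estimate in balls of radius comparable to $\eps$. In this section, constants depend only on $\Omega$ and $u_0$.

We write $A(\xi):=(|\xi|^2-1)\xi$. From the identity
\[
(A(\xi)-A(\xi'))\cdot(\xi-\xi')=\tfrac12\big(|\xi|^2+|\xi'|^2-2\big)|\xi-\xi'|^2+\tfrac12\big(|\xi|^2-|\xi'|^2\big)^2
\]
we get
\begin{equation}\label{mono}
(A(\xi)-A(\xi'))\cdot(\xi-\xi')\ge\tfrac18|\xi-\xi'|^4\qquad\text{whenever }|\xi'|\ge2 .
\end{equation}

\begin{lemma}\label{lem:bar}
There is $\eps_0>0$ such that, for every $\eps\le\eps_0$ and $x_0\in\partial\Omega$, there exists $h\in C^\infty(\overline\Omega)$ with the following properties. First,
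\begin{equation}\label{bar1}
h\ge c\sqrt{\eps|x-x_0|}\quad\text{in }\overline\Omega,\qquad h\le C\eps\quad\text{in }\Omega\cap B_{2\eps}(x_0).
\end{equation}
Second, the functions $h_\pm:=h\pm u_0$ satisfy, in $\Omega$,
\begin{equation}\label{bar2}
2\le|\nabla h_\pm|\le C,\qquad\eps|\Delta h_\pm|\le C,\qquad\eps\,|\Delta h_\pm|^2\le-\div A(\nabla h_\pm).
\end{equation}
\end{lemma}

\begin{proof}
Assume $x_0=0$, and let $B_\rho(y_0)$ be an exterior ball touching $\partial\Omega$ at $0$, with $\rho$ independent of $x_0$. We denote by $\mathsf A$ any symmetric matrix with eigenvalues in $[1,4]$. The function
\[
H(x):=\rho^{-4N}-|x-y_0|^{-4N}
\]
satisfies $0\le H\le C|x|$, $|\nabla H|\ge c$ and $\mathrm{tr}(\mathsf AD^2H)\le-c$ in $\overline\Omega$. For parameters $\eta\le1\le L,T$ with $T\eps\le1$, we set
\[
\langle x\rangle:=\sqrt{|x|^2+T^2\eps^2},\qquad\varrho:=H+\eta\langle x\rangle,\qquad h:=LH+\sqrt{\eps\varrho} .
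\]
Then $\eta\langle x\rangle\le\varrho\le C\langle x\rangle$, and
\[
D^2h=L\,D^2H+\frac12\sqrt{\frac\eps\varrho}\Big(D^2\varrho-\frac{\nabla\varrho\otimes\nabla\varrho}{2\varrho}\Big).
\]
We have $\mathrm{tr}(\mathsf AD^2\varrho)\le C\eta/\langle x\rangle\le C\eta/\varrho$, and $|\nabla\varrho|\ge c$ for small $\eta$. So we can fix $\eta$ in such a way that
\[
\mathrm{tr}(\mathsf AD^2h)\le-c\,\Gamma,\qquad|D^2h|\le C\,\Gamma,\qquad\text{where }\ \Gamma:=L+\sqrt\eps\,\varrho^{-3/2},
\]
with $c$ and $C$ independent of $L$, $T$ and $\eps$.

Next we fix $L$ so large that the same two inequalities hold for $h_\pm$, with other constants, and that $L|\nabla H|\ge3+|\nabla u_0|$. Since $\varrho\ge\eta T\eps$, we have $|\nabla\sqrt{\eps\varrho}|\le1$ for large $T$, and so $2\le|\nabla h_\pm|\le C$.

For $|\xi|\ge2$, the matrix $DA(\xi)/(|\xi|^2-1)$ has eigenvalues in $[1,4]$. Hence $-\div A(\nabla h_\pm)\ge c\,\Gamma$, while $\eps|\Delta h_\pm|^2\le C\eps\Gamma^2$. Finally, $\eps\Gamma\le L\eps+(\eta T)^{-3/2}$ is as small as we wish, if we choose first $T$ large and then $\eps_0$ small. This proves \eqref{bar2}, and \eqref{bar1} is clear from the definition of $h$.
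\end{proof}

\begin{proposition}\label{prop:en}
Let $\eps\le\eps_0$, and let $u\in C^\infty(\overline\Omega)$ be a critical point of $E_\eps$ with $u-u_0\in H^2_0(\Omega)$. Then, for every $x_0\in\partial\Omega$,
\begin{equation}\label{locen}
\int_{\Omega\cap B_{2\eps}(x_0)}\eps^2|\Delta u|^2+|\nabla u|^4\,dx\le C\eps^N .
\end{equation}
\end{proposition}

\begin{proof}
With $h$ as in Lemma \ref{lem:bar}, let
\[
z_\pm:=\pm(u-u_0)-h=\pm u-h_\pm,\qquad F_\pm:=e^{z_\pm/(4\eps)} .
\]
The function
\[
4\eps(F_+-F_-)=8\eps\,e^{-h/(4\eps)}\sinh\frac{u-u_0}{4\eps}
\]
vanishes on $\partial\Omega$ together with its gradient, so it is an admissible test function. As $A$ is odd, we obtain
\begin{equation}\label{test}
0=\sum_\pm\int_\Omega F_\pm\Big[\big(\eps\Delta z_\pm+\eps\Delta h_\pm\big)\Big(\eps\Delta z_\pm+\frac14|\nabla z_\pm|^2\Big)+A(\nabla z_\pm+\nabla h_\pm)\cdot\nabla z_\pm\Big]dx .
\end{equation}
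We use the inequality $(X+X')(X+X'')\ge\frac12(X^2-X'^2-X''^2)$ for the first term, and \eqref{mono} for the second one. The square bracket is then at least
\[
\frac{\eps^2}2|\Delta z_\pm|^2+\Big(\frac18-\frac1{32}\Big)|\nabla z_\pm|^4-\frac{\eps^2}2|\Delta h_\pm|^2+A(\nabla h_\pm)\cdot\nabla z_\pm .
\]
Since $F_\pm\nabla z_\pm=4\eps\nabla F_\pm$ and $z_\pm=-h$ on $\partial\Omega$, an integration by parts and \eqref{bar2} give
\[
\int_\Omega F_\pm A(\nabla h_\pm)\cdot\nabla z_\pm\,dx\ge4\eps^2\int_\Omega F_\pm|\Delta h_\pm|^2\,dx-C\eps\int_{\partial\Omega}e^{-h/(4\eps)}\,d\mathcal H^{N-1}.
\]
By \eqref{bar1}, the boundary integral is at most $C\eps^{N-1}$. Therefore \eqref{test} implies that
\[
\sum_\pm\int_\Omega F_\pm\big(\eps^2|\Delta z_\pm|^2+|\nabla z_\pm|^4\big)dx\le C\eps^N .
\]
At each point of $\Omega\cap B_{2\eps}(x_0)$ we have $\max\{F_+,F_-\}\ge e^{-h/(4\eps)}\ge c$. Since $|\nabla h_\pm|$ and $\eps|\Delta h_\pm|$ are bounded, \eqref{locen} follows.
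\end{proof}

We can now prove part $(3)$ of Theorem \ref{main}.

\begin{theorem}\label{thm:bdry}
Let $N\le3$ and $\eps\in(0,1]$. Every critical point $u\in u_0+H^2_0(\Omega)$ of $E_\eps$ is smooth in $\overline\Omega$ and satisfies $\sup_\Omega\mathcal P\le C(\Omega,u_0)$.
\end{theorem}

\begin{proof}
We use the global and local $W^{4,m}$ estimates for the bilaplacian with clamped boundary conditions, see \cite{adn} and \cite[Chapter 2]{ggs}. Let $U\in H^2$ solve $\Delta^2U=\div A(\nabla U)$, with smooth clamped data. Since $N\le3$, we have $\nabla U\in L^6$, so
\[
|\div A(\nabla U)|\le C(1+|\nabla U|^2)|D^2U|\in L^{6/5}.
\]
Hence $U\in W^{4,6/5}\subset W^{3,2}$. Then the right hand side is in $L^6$, and $U\in W^{4,6}\subset C^3$. In this way an $H^2$ bound gives a $C^3$ bound, both globally and in a smaller neighborhood of a boundary point. Further iteration gives $U\in C^\infty$. After scaling, this shows that $u\in C^\infty(\overline\Omega)$.

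If $\eps\ge\eps_0$, testing the equation with $u-u_0$ bounds $u$ in $H^2(\Omega)$, and the conclusion follows from the previous remark.

If $\eps\le\eps_0$ and $x_0\in\partial\Omega$, let $U(y):=\eps^{-1}(u(x_0+\eps y)-u_0(x_0))$. It solves $\Delta^2U=\div A(\nabla U)$. In $B_2$, the rescaled boundary and the rescaled data are smooth uniformly in $\eps$ and $x_0$. By \eqref{locen} and the Poincar\'e inequality, $U$, $\nabla U$ and $\Delta U$ are bounded in $L^2$ on the part of the rescaled domain inside $B_2$. Boundary estimates for the Laplacian then bound $U$ in $H^2$ on the part inside $B_{3/2}$. Consequently $|\Delta U(0)|\le C$, that is, $\eps|\Delta u(x_0)|\le C$.

Since $\nabla u=\nabla u_0$ on $\partial\Omega$, we have shown that $\mathcal P\le C$ on $\partial\Omega$. Proposition \ref{prop:max} then gives $\mathcal P\le\max\{N,C\}$ in $\Omega$.
\end{proof}

\section{Further properties: other boundary conditions and a Liouville theorem}\label{sec:further}

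For periodic or hinged boundary conditions, the explicit bound holds for every $\eps$ and in every dimension.

\begin{proposition}
Let $u$ be a critical point of $E_\eps$, with $\eps>0$. Then $|\nabla u|^2+\sqrt2\,\eps|\Delta u|\le N$ in each of the following cases:
\begin{enumerate}
\item $\Omega=\R^N$ and $u$ is periodic with respect to a lattice of rank $N$;
\item $\Omega$ is a smooth bounded domain whose boundary has nonnegative mean curvature, $u\in C^3(\overline\Omega)$, and $u=\Delta u=0$ on $\partial\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases an affine solution is constant. So $(1)$ follows from Proposition \ref{prop:max}.

In case $(2)$, suppose that $\max\mathcal P>N$. By Proposition \ref{prop:max}, the maximum is attained only on $\partial\Omega$, say at $x_0$. There $v=0$ and $a>0$, so \eqref{coop} holds near $x_0$. The Hopf lemma gives $\partial_\nu P_\pm(x_0)>0$, where $\nu$ is the outer normal. Adding the two inequalities, $\partial_\nu|\nabla u|^2(x_0)>0$.

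On the other hand, let $\mathcal H\ge0$ be the sum of the principal curvatures of $\partial\Omega$. The boundary conditions give $u_{\nu\nu}=-\mathcal Hu_\nu$, so that $\partial_\nu|\nabla u|^2=-2\mathcal Hu_\nu^2\le0$, a contradiction.
\end{proof}

Theorem \ref{thm:bdry} also shows that no structure finer than $\eps$ can appear.

\begin{proposition}
In the setting of Theorem \ref{thm:bdry}, we have $|D^ju|\le C_j\,\eps^{1-j}$ in $\overline\Omega$ for every $j\ge1$, with $C_j$ independent of $\eps$.
\end{proposition}

\begin{proof}
For $x_0\in\overline\Omega$, the function $\eps^{-1}(u(x_0+\eps y)-u(x_0))$ solves the equation with $\eps=1$. Its gradient and Laplacian are bounded by Theorem \ref{thm:bdry}, and its boundary data are uniformly smooth. The bootstrap in the proof of that theorem applies in balls of unit size.
\end{proof}

Finally, the scale invariance of \eqref{est} leads to a Liouville theorem, which covers $\Delta^2u=\Delta_pu$ for all $p>2$ and all $N$. The growth condition is optimal, since affine functions are solutions.

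\begin{theorem}
Assume \eqref{H1} and $a_0\ge0$. Let $u$ be a weak solution of \eqref{eq} in $\R^N$ with $g=0$. If $u(x)=o(|x|)$ as $|x|\to\infty$, then $u$ is constant.
\end{theorem}

\begin{proof}
Let $\zeta\in C_c^\infty(B_{2R})$ be a standard cutoff function, equal to $1$ in $B_R$. Let $\delta:=R^{-1}\sup_{B_{2R}}|u|$, which tends to zero as $R\to\infty$, and fix an integer $m\ge2\kappa+2$. In this proof constants may depend on $\eps$ and $a$. Testing \eqref{eq} with $u\zeta^m$, we get
\[
\int\Big(\frac{\eps^2}2v^2+aw^2\Big)\zeta^m\,dx\le C\int_{B_{2R}}\frac{w^2\zeta^{m-2}+\delta^2}{R^2}+\delta\,aw\,\zeta^{m-1}\,dx .
\]
By \eqref{H1} and \eqref{el}, we have $a(t)\ge ct^{2/\kappa}$ for $t\ge1$, and $a(t)\le C(1+t)^{2\kappa}$ for all $t$. The first bound gives $w^2\zeta^{m-2}\le C(aw^2\zeta^m+1)$. The second one gives $aw\zeta^{m-1}\le aw^2\zeta^m+C$, as one sees by distinguishing $w\zeta\ge1$ from $w\zeta\le1$.

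For large $R$ we can absorb the terms containing $aw^2\zeta^m$. Using \eqref{el} again,
\[
\frac1{R^N}\int_{B_R}\Pi^2\,dx\le C\big(\delta+R^{-2}\big).
\]
Since $b=0$, letting $R\to\infty$ in \eqref{est} shows that $\Pi\equiv0$.
\end{proof}

\end{document}
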